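\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\mk}{\mathfrak m}
\newcommand{\poly}{\operatorname{poly}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Generating random elements of braid groups\\ and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give an algorithm that produces an exactly uniform random element of length $k$ in the braid group $B_n$, where length is measured in the Artin generators and their inverses. For each fixed $n$, its expected running time is polynomial in $k$. The same holds for every finite generating set of a braid group or of a mapping class group, although for some of these generating sets it is NP-hard to compute the length of an element.

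As a consequence, the number of elements of length $k$ admits a fully polynomial randomised approximation scheme.
\end{abstract}

\section{Introduction}

Computer experiments with braids, and the cryptographic protocols built on them, start from braids chosen at random. The natural meaning of a random braid of length $k$ is a uniformly distributed element of the sphere of radius $k$ in the Cayley graph of $B_n$. For the monoid of positive braids, Gebhardt and Gonz\'alez-Meneses \cite{GGM} showed how to sample this distribution in polynomial time. For the group itself, one has had to use procedures such as the following:
\begin{enumerate}
\item Multiply $k$ letters chosen at random among the Artin generators $\sigma_i$ and their inverses.
\item Choose a random positive braid, or a random Garside normal form, and multiply it by a power of the half twist $\Delta$.
\item List all braids of length $k$ and pick one.
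\end{enumerate}
The first procedure usually returns a braid shorter than $k$, and it is biased even when it does not. For $k=2j$, it returns $\sigma_1^j\sigma_3^j$ exactly $\binom{2j}{j}$ times as often as $\sigma_1^{2j}$. The second samples a different distribution. The third takes exponential time; see \cite{Fromentin} for such computations in $B_4$.

The method of \cite{GGM} relies on two features of the monoid. All positive words for a braid have the same length, and the braids with a given prefix can be counted by inclusion and exclusion over least common multiples. The group has neither feature. When $n$ is allowed to vary, even deciding whether a word is shortest is co-NP-complete \cite{PR}.

In this paper we solve the generation problem for each braid group, and for each mapping class group, with respect to any word metric.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a braid group $B_n$ with $n\ge3$, or a subgroup of finite index in the mapping class group of a connected orientable surface of genus $g$ with $p$ punctures, where $3g-3+p\ge1$. Fix any finite symmetric generating set of $\Gamma$.

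There is a randomised algorithm that, given $k$, outputs a word of length $k$ representing an element that is exactly uniformly distributed among the elements of $\Gamma$ of length $k$. Its expected running time is polynomial in $k$.
\end{theorem}

The group and the generating set are fixed. The polynomial depends on them, and so do some finite tables that are built into the algorithm. We prove that these tables exist but do not compute them. Thus, unlike \cite{GGM}, we obtain neither a practical program nor a bound that is polynomial in~$n$. On the other hand, expected time cannot in general be replaced by worst-case time unless $\mathrm{NP}=\mathrm{coNP}$ (Proposition~\ref{P:worst}).

Uniform generation was known when a finite state automaton accepts one geodesic word for each element, since the recursive method \cite{FZV} then applies. This covers hyperbolic groups \cite{Epstein}, the Artin generators of $B_3$ \cite{Sabalka,MaMa}, and the Garside generators of $B_n$ \cite{Charney}. To our knowledge, no polynomial-time method has been published for the Artin generators of any $B_n$ with $n\ge4$. Uniform positive braids are studied further in \cite{AGJM}. For arbitrary generating sets, Choi \cite{Choi} proved that pseudo-Anosov elements are generic in balls, and Ding and Yang \cite{DY} proved growth gaps and exponential genericity in all acylindrically hyperbolic groups. Our Sections~\ref{S:counting} and~\ref{S:apart} are in the spirit of these two papers, but do not depend on them.

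Genericity alone does not give Theorem~\ref{T:main}. An exact algorithm must also handle the exceptional elements. They form an exponentially small fraction of the sphere, but an exhaustive search for their geodesics may cost a much larger exponential factor. Our main tool, Theorem~\ref{T:test}, closes this gap. It is a polynomial-time test that accepts every product of a prescribed kind, and accepts hardly more elements than there are words of that kind. With it we can search for exceptional geodesics at a total cost, summed over all inputs, that is within a polynomial factor of the size of the sphere.

The paper is organised as follows. Section~\ref{S:structure} reduces Theorem~\ref{T:main} to a growth estimate and an algorithm for computing shortest words. The growth estimate is proved in Section~\ref{S:counting}. Section~\ref{S:apart} shows that two geodesics can stay apart only by using words of a rare kind. Section~\ref{S:test} constructs the test, and Section~\ref{S:lex} uses it to compute shortest words. Section~\ref{S:complexity} treats approximate counting and worst-case complexity.

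\section{Structure of the algorithm}\label{S:structure}

Let $\Sigma$ be a surface as in Theorem~\ref{T:main}, and put $\xi=3g-3+p$. Throughout, $G$ is a subgroup of finite index in the mapping class group of $\Sigma$, and $\A$ is a totally ordered finite symmetric generating set of $G$. Braid groups are reduced to this case at the end of the section. All constants, and all bounds written $\poly(\cdot)$, may depend on $G$ and $\A$. Random choices are made with fair coins.

The group $G$ is automatic \cite{Mosher}. So from a word of length $m$ one can compute in time $\poly(m)$ a normal form that depends only on the element represented \cite{Epstein}. We store sets of elements as search trees of normal forms. Looking up or inserting an element then costs $\poly(m)$ when all words involved have length at most $m$.

We write $|g|$ for the length of $g\in G$. For a word $w$, we write $w(t)$ for the element represented by its first $t$ letters, and $w[i,j]$ for the factor consisting of letters $i+1,\dots,j$. We regard $w$ as the path with vertices $w(0),w(1),\dots$. The following definition extends that of \cite{GGM}.

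\begin{definition}
The \textbf{lex-representative} $\omega(g)$ of $g\in G$ is the lexicographically least among the shortest words representing $g$. Let $L$ be the set of lex-representatives and $L_k$ the set of those of length $k$. Put $s_k=|L_k|$ and $b_k=s_0+\dots+s_k$.
\end{definition}

Every factor of a word in $L$ is in $L$, so $s_{i+j}\le s_is_j$. Hence $\lambda=\lim s_k^{1/k}$ exists and $s_k\ge\lambda^k$ for all $k$. As $G$ contains a non-abelian free group, $\lambda>1$. We shall prove the following two statements in Proposition~\ref{P:growth} and Theorem~\ref{T:extend}.
\begin{enumerate}[(A)]
\item There is a constant $C_1$ such that $b_k\le C_1\lambda^k$ for all $k$.
\item There is a deterministic algorithm that, given $\omega(g)$, computes $\omega(ga)$ for all $a\in\A$, and whose running time $\tau(g)$ satisfies
\[
\sum_{|g|=k}\tau(g)\le\poly(k)\,\lambda^k .
\]
\end{enumerate}

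Given these, we can sample from balls by joining two random halves, as in Algorithm~\ref{A:ball}. This is the \emph{dimerisation} method used for self-avoiding walks \cite[Chapter~9]{MS}.

\begin{algorithm}[ht]
\caption{$\textsc{Ball}(k)$: a uniformly random word of $L_0\cup\dots\cup L_k$}
\label{A:ball}
\begin{algorithmic}[1]
\IF{$k\le1$}
\RETURN a uniformly random word of $L_0\cup\dots\cup L_k$
\ENDIF
\STATE $k_1:=\lfloor k/2\rfloor$; \ $k_2:=\lceil k/2\rceil$
\LOOP
\STATE $u:=\textsc{Ball}(k_1)$; \ $v:=\textsc{Ball}(k_2)$
\IF{$v$ is empty}
\RETURN $u$
\ENDIF
\IF{$|u|=k_1$}
\STATE Append the letters of $v$ to $u$ one by one. Use (B) to test whether the word is still in $L$, and stop at the first failure.\label{A:ball:test}
\IF{there was no failure}
\RETURN $uv$
\ENDIF
\ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{T:ball}
Suppose that \textup{(A)} and \textup{(B)} hold. Then Algorithm~\ref{A:ball} is correct and runs in expected time $\poly(k)$, and Theorem~\ref{T:main} holds for $G$.
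\end{theorem}

\begin{proof}
Call one pass through the loop a trial. By induction, $u$ and $v$ are independent and uniform. Each word of $L$ of length at most $k$ is returned for exactly one pair $(u,v)$. So the output is uniform, and a trial succeeds with probability
\begin{equation}\label{E:pk}
p_k=\frac{b_k}{b_{k_1}b_{k_2}}\ge C_1^{-2}.
\end{equation}
Line~\ref{A:ball:test} applies (B) only to words of $L$. A given word of $L_{k_1+l}$ is a prefix of $uv$, with $|u|=k_1$, with probability at most $b_{k_2-l}/(b_{k_1}b_{k_2})\le C_1\lambda^{-k_1-l}$. By (B), the expected cost of this line is $\poly(k)$.

The trials are independent and identically distributed. By Wald's identity, the expected running time $f(k)$ satisfies
\[
f(k)\le C_1^2\big(f(k_1)+f(k_2)+\poly(k)\big),
\]
so it is polynomially bounded. To sample the sphere, repeat $\textsc{Ball}(k)$ until the result has length $k$. Each attempt succeeds with probability $s_k/b_k\ge1/C_1$.
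\end{proof}

Now let $n\ge3$. The quotient $G=B_n/\langle\Delta^2\rangle$ has finite index in the mapping class group of the sphere with $n+1$ punctures \cite[Chapter~9]{FM}. Let $\A'$ be a finite symmetric generating set of $B_n$, and let $\A$ consist of the non-trivial images of its elements in $G$. Since $\Delta^2$ has non-zero exponent sum, a braid is determined by its image in $G$ and its exponent sum. Let $e_0$ be the largest exponent sum of an element of $\A'$.

\begin{theorem}\label{T:braid}
Suppose that \textup{(A)} and \textup{(B)} hold for $G=B_n/\langle\Delta^2\rangle$. Then Theorem~\ref{T:main} holds for $B_n$ and $\A'$.
\end{theorem}

\begin{proof}
We repeat the following trial until it succeeds.
\begin{enumerate}
\item Obtain $\omega(h)$ from $\textsc{Ball}(k)$, and choose an integer $e\in[-e_0k,e_0k]$ uniformly.
\item Compute the component $I(h)$ of $1$ in the subgraph of the Cayley graph of $G$ spanned by $\{x:|x|+|hx|\le k\}$. To do so, explore it from $1$, store $\omega(x)$ and $\omega(hx)$ with each vertex $x$, and apply (B) to these two words in order to examine the neighbours of $x$.
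\item Form the graph with vertex set $I(h)\times[-e_0k,e_0k]$, in which a letter of $\A'$ multiplies the first coordinate by its image and adds its exponent sum to the second. If the distance from $(1,0)$ to $(h^{-1},e)$ is exactly $k$, output the label of a shortest path.
\end{enumerate}
Suppose that a word of length at most $k$ over $\A'$ maps to $h^{-1}$. Then the image $x$ of any prefix satisfies $|x|+|hx|\le k$, so the word labels a path in the graph of step~3. Hence the trial succeeds if and only if there is a braid with image $h^{-1}$ and exponent sum $e$, and this braid has length $k$.

Thus every braid of length $k$ is output with the same probability $1/\big(b_k(2e_0k+1)\big)$. There are at least $s_k$ such braids, since the words of $L_k$ lift to geodesic words. So a trial succeeds with probability at least $1/\big(C_1(2e_0k+1)\big)$.

Steps 2 and 3 cost at most $\sum_{x\in I(h)}\big(\tau(x)+\tau(hx)+\poly(k)\big)$. The map $(h,x)\mapsto(x,hx)$ is injective. Hence the sum of this cost over all $h$ is at most
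\[
\sum_{|x|+|y|\le k}\big(\tau(x)+\tau(y)+\poly(k)\big)\le\poly(k)\,\lambda^k ,
\]
by (A) and (B). As $b_k\ge\lambda^k$, a trial has expected cost $\poly(k)$, and Wald's identity finishes the proof.
\end{proof}

\section{Counting elements of a given length}\label{S:counting}

An isometric action is \emph{acylindrical} if for every $\varepsilon$ there are $\rho$ and $N$ such that at most $N$ elements move both of two given points at distance at least $\rho$ by at most $\varepsilon$. The group $G$ is acylindrically hyperbolic \cite{Bowditch,Osin}. By a theorem of Balasubramanya \cite{Bal}, it therefore has a generating set, in general infinite, whose Cayley graph $X$ is quasi-isometric to a tree and carries a non-elementary acylindrical action of $G$. Adding the finite set $\A$ to this generating set preserves these properties, so we assume that it contains $\A$.

Let $d$ be the metric of $X$. Put $\|g\|=d(1,g)\le|g|$ and $(g\,|\,h)=\frac12\big(\|g\|+\|h\|-d(g,h)\big)$. There is an integer $\delta\ge1$ such that
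\begin{equation}\label{E:hyp}
(f\,|\,h)\ge\min\{(f\,|\,g),(g\,|\,h)\}-\delta
\end{equation}
for all $f,g,h$, and such that
\begin{equation}\label{E:tree}
d(x,y)\le d(o,x)+d(o,y)-2z+\delta
\end{equation}
whenever $x$ and $y$ are joined by a path whose vertices all have distance at least $z$ from $o$. The first inequality is hyperbolicity. The second follows from the bottleneck property of quasi-trees: every path from $x$ to $y$ passes uniformly close to every point of a geodesic $[x,y]$ (see \cite[Section~2]{Bal}). One applies this to the point of $[x,y]$ nearest to $o$.

The next proof inserts separating elements, as in \cite{Yang,FS}. It is modelled on the classical estimate for bridges in the theory of self-avoiding walks \cite{MS}.

\begin{lemma}\label{L:level}
There is an integer $C_0$ such that $\sum_{\|g\|=D}\lambda^{-|g|}\le C_0$ for every $D\ge0$.
\end{lemma}

\begin{proof}
There are three independent loxodromic elements $f_1,f_2,f_3$ \cite[Theorem~1.1]{Osin}. Choose $\kappa$ such that $(f_i^j\,|\,f_l^j)\le\kappa-\delta$ for all $i\ne l$ and $j\in\mathbb Z$, and put $a=4\kappa+2\delta$. Let $\rho$ and $N$ be the constants of acylindricity for $\varepsilon=a+2\delta$. Put $e_i=f_i^j$, with $j$ so large that $\|e_i\|>a+\rho$ for all $i$, and put $c=\max_i|e_i|$.

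Let $\|g\|=\|g'\|=D$. By \eqref{E:hyp}, at most one $e_i$ has $(g^{-1}\,|\,e_i)>\kappa$, and at most one has $(e_i^{-1}\,|\,g')>\kappa$. Let $e$ be an $e_i$ with neither property, and put $x=geg'$. Then $(e\,|\,eg')\ge\|e\|-\kappa>\kappa+\delta$, so \eqref{E:hyp} gives $(g^{-1}\,|\,eg')\le\kappa+\delta$. Hence
\[
2D+\|e\|-a\le\|x\|\le2D+\|e\| .
\]
In particular, $2D\le\|x\|\le2D+c$ and $(g\,|\,x)\ge D-a/2$.

Suppose that a second pair $(\hat g,\hat g')$ gives the same $e$ and $x$. Then $(g\,|\,\hat g)\ge D-a/2-\delta$, so $d(g,\hat g)\le a+2\delta$. The same argument for $x^{-1}$ gives $d(g'^{-1},\hat g'^{-1})\le a+2\delta$, that is, $d(ge,\hat ge)\le a+2\delta$. Thus $\hat gg^{-1}$ moves both $g$ and $ge$ by at most $a+2\delta$. So each $x$ arises from at most $3N$ pairs.

For $0<t<1/\lambda$, let $Z(D)=\sum_{\|g\|=D}t^{|g|}$ and $Z=\sup_DZ(D)$. This supremum is finite because $\sum_gt^{|g|}$ converges. We have shown that
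\[
t^cZ(D)^2\le3N\sum_{D'=2D}^{2D+c}Z(D')\le3N(c+1)Z .
\]
Therefore $Z\le3N(c+1)t^{-c}$. Now let $t$ increase to $1/\lambda$.
\end{proof}

The \emph{diameter} of a word is the diameter in $X$ of its set of vertices. Part (a) of the next proposition is statement (A). Such a bound is noted as unknown in \cite{DY}, so we include the proof.

\begin{proposition}\label{P:growth}
There is a constant $C_1\ge1$ with the following properties.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $b_k\le C_1\lambda^k$ for all $k$.
\item For all integers $K,D\ge1$, at most $2C_1\,2^{-K/(2C_0D)}\lambda^K$ words of $L_K$ have diameter less than $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a_j=s_j\lambda^{-j}$. Since $\|g\|\le|g|$, Lemma~\ref{L:level} gives $a_0+\dots+a_k\le C_0(k+1)$. So fewer than half of these terms exceed $2C_0$, and there is a $j$ with $a_j\le 2C_0$ and $a_{k-j}\le2C_0$. Then $a_k\le a_ja_{k-j}\le4C_0^2$. Summing a geometric series proves (a).

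Let $c_j\lambda^j$ be the number of words of $L_j$ of diameter less than $D$. Then $c_{i+j}\le c_ic_j$ and $c_j\le C_1$. Lemma~\ref{L:level} gives $\sum_jc_j\le C_0D$, so $c_j\le\frac12$ for some $j$ with $1\le j\le2C_0D$. Hence $c_K\le C_12^{-\lfloor K/j\rfloor}$, which proves (b).
\end{proof}

\section{Geodesics that stay apart}\label{S:apart}

From now on, $\rho\ge1$ is an integer given by acylindricity for $\varepsilon=2\delta$. Our first lemma says that two short paths that cross the same long segment of $X$ are close in the word metric.

\begin{lemma}\label{L:cross}
For every $M$ there is an $R(M)$ with the following property. If
\[
d(x,x')\le\delta,\quad d(y,y')\le\delta,\quad d(x,y)\ge\rho,\quad|x^{-1}y|\le M,\quad|x'^{-1}y'|\le M,
\]
then $|x^{-1}x'|\le R(M)$.
\end{lemma}

\begin{proof}
There are finitely many possibilities for $u=x^{-1}y$ and $u'=x'^{-1}y'$. Fix them. The element $g=x'^{-1}x$ satisfies $d(g,1)\le\delta$ and $d(gu,u')\le\delta$. If $g_0$ is one such element, then $g_0^{-1}g$ moves both $1$ and $u$ by at most $2\delta$. So there are finitely many such $g$.
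\end{proof}

Let $A$ and $D$ be positive integers and put $K=AD$. We cut words into consecutive factors of length $K$, called \emph{windows}. A window is \emph{slow} if its diameter is less than $D$, and \emph{fast} otherwise. We show that the progress made in fast windows of a geodesic is not undone later.

\begin{lemma}\label{L:progress}
Given $A$, the following holds for all sufficiently large $D$. If a geodesic word $w$ consists of $r$ windows, of which at least half are fast, then $\|w(rK)\|\ge rD/8$.
\end{lemma}

\begin{proof}
Put $h(t)=\|w(t)\|$. For the $j$-th window, let $o_j$ be the difference between the maximum and the minimum of $h$ on it. Let $d_j$ be the maximum of $h(s)-h(t)$ over times $s\le t$ in it. Across this window, $h$ increases by at least $o_j-2d_j$. By \eqref{E:tree}, a fast window has $2o_j\ge D-\delta$. Hence
\begin{equation}\label{E:drop}
h(rK)\ge\frac{r(D-\delta)}4-2\sum_jd_j .
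\end{equation}

For each $j$, fix times $s\le t$ that realise $d_j$. For each of the $d_j$ integers $z$ with $h(t)\le z<h(s)$, let $\alpha_z$ be the last time before $s$, and $\beta_z$ the first time after $s$, at which $h=z$. Then $h>z$ strictly between these times, so \eqref{E:tree} gives $d(w(\alpha_z),w(\beta_z))\le\delta$. As $z$ increases, $\alpha_z$ increases and $\beta_z$ decreases. The step ending at $\beta_z$ lies in window $j$, and the step starting at $\alpha_z$ lies in some window $i\le j$. We charge $z$ to the pair $(i,j)$.

We claim that each pair is charged fewer than $D/100$ times. The integers charged to $(i,j)$ form an interval $z_0,\dots,z_0+m-1$. Suppose that $m\ge D/100$. Put $J=\lfloor m/(2\rho)\rfloor$, which is at least $m/(4\rho)$ for large $D$, and put $z_l=z_0+l\rho$ for $0\le l\le J$. The $J$ positive numbers
\[
(\alpha_{z_{l+1}}-\alpha_{z_l})+(\beta_{z_l}-\beta_{z_{l+1}})
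\]
have sum at most $2K$. So one of them is at most $M=800\rho A$. For this $l$, Lemma~\ref{L:cross} shows that $w(\alpha_{z_l})$ and $w(\beta_{z_l})$ are at word distance at most $R(M)$. But $w$ is geodesic, and $\beta_{z_l}-\alpha_{z_l}\ge2(h(s)-z_l)\ge m$. This is a contradiction if $D>100R(M)$.

Any two of the open intervals $(\alpha_z,\beta_z)$, for the same window or different windows, are nested or disjoint. So there are no charged pairs $(i,j)$ and $(i',j')$ with $i<i'<j<j'$. The charged pairs with $i<j$ therefore form an outerplanar graph on $r$ vertices, which has at most $2r$ edges. Counting also the pairs with $i=j$, we get $\sum_jd_j\le3rD/100$. The lemma follows from \eqref{E:drop} once $D\ge4\delta$.
\end{proof}

Let $w$ and $q$ be geodesic words. A multiple $t$ of $K$ that exceeds neither of their lengths is called \emph{$R$-close} if $|w(t)^{-1}q(t)|\le R$.

\begin{proposition}\label{P:apart}
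Let $A$ and $D$ be as in Lemma~\ref{L:progress}. There are $R\ge2K+2$ and $r_0\ge1$ with the following property. If $i$ and $j=i+rK$ are consecutive $R$-close times of geodesic words $w$ and $q$, and $r\ge r_0$, then at least half of the windows of $q[i,j]$ are slow.
\end{proposition}

\begin{proof}
Put $M=96\rho A$ and $R=2R(M)+2K+2$. Suppose that the conclusion fails for some large $r$. By Lemma~\ref{L:progress}, $H=d(q(i),q(j))$ is at least $rD/8$. Call $d(q(i),x)$ the height of $x$.

Let $p$ be a path that goes from $q(i)$ to $w(i)$ in at most $R$ steps, follows $w$ to $w(j)$, and goes on to $q(j)$ in at most $R$ steps. For $0\le z\le H$, let $q_z$ and $p_z$ be the last vertices of height $z$ on $q[i,j]$ and on $p$. They are joined through $q(j)$ by a path of height at least $z$, so $d(q_z,p_z)\le\delta$ by \eqref{E:tree}.

Put $J=\lceil H/(4\rho)\rceil$ and $z_l=\lceil H/3\rceil+l\rho$ for $0\le l\le J$. For large $r$, these heights lie in $[H/3,2H/3]$, and the two paths have total length at most $3rK$. So for some $l<J$, both paths pass from their vertex at height $z_l$ to their vertex at height $z_{l+1}$ in at most $3rK/J\le M$ steps. By Lemma~\ref{L:cross}, the vertices $q_{z_l}$ and $p_{z_l}$ are at word distance at most $R(M)$.

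For large $r$ we also have $H/3>R+K$. Then $p_{z_l}=w(t')$ for some $t'$, and $q_{z_l}=q(t)$ with $i+K<t<j-K$. Both words are geodesics starting at $1$, so $|t-t'|\le R(M)$ and $|w(t)^{-1}q(t)|\le2R(M)$. The largest multiple of $K$ not exceeding $t$ is therefore an $R$-close time strictly between $i$ and $j$. This is a contradiction.
\end{proof}

\section{Recognising products of low cost}\label{S:test}

Let $U$ be a finite subset of $G$. A \emph{cost function} is a map $c:U\to\mathbb N$ with $\sum_{u\in U}2^{-c(u)}\le1$. For given $r$ and $t$, at most $2^t$ sequences in $U^r$ have total cost at most $t$. It may be hard to decide whether a given element is the product of such a sequence. The following theorem says that the problem becomes easy if we tolerate a slightly larger set.

\begin{theorem}\label{T:test}
Fix $U$, $c$ and $\varepsilon>0$. There are a constant $C_2$, sets $P(r,t)\subset G$ with
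\[
|P(r,t)|\le C_2\,2^{\,t+\varepsilon r},
\]
and an algorithm with the following properties. Its input is a word of length $m$, representing $x\in G$, and integers $r,t\ge0$. It runs in time $\poly(m+r+t)$. It accepts if $x=u_1\cdots u_r$ for some $u_i\in U$ with $\sum c(u_i)\le t$, and it accepts only if $x\in P(r,t)$.
\end{theorem}

The idea is to project the unknown path $u_1\cdots u_r$ onto a hull of $1$ and $x$. This hull has polynomial size, so the projected path can be found by dynamic programming. Projecting changes the steps of the path, but we shall see that a step of length $\ell$ can change in only $\poly(\ell)$ ways.

\subsubsection*{Subsurface projections}

We use the machinery of Masur and Minsky \cite{MM1,MM2}. A \emph{domain} is an isotopy class of connected essential subsurfaces of $\Sigma$ other than pairs of pants; annuli and $\Sigma$ itself are included. Each domain $W$ has a curve graph $\CC(W)$. A curve \emph{cuts} $W$ if it has non-empty projection to $\CC(W)$.

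Two distinct domains are \emph{disjoint} if they have disjoint representatives. If distinct domains $V$ and $W$ are not disjoint, then either $\partial W$ cuts $V$, or $V$ is nested in $W$ and $\partial V$ cuts $W$.

Fix a complete marking $\mk$. For $a,b\in G$, let $d_W(a,b)$ be the diameter of the union of the projections of $a\mk$ and $b\mk$ to $\CC(W)$. We use the same notation when an argument is a multicurve cutting $W$. These functions are equivariant and satisfy the triangle inequality. Put
\begin{gather*}
\langle a,b\rangle_y^W=\tfrac12\big(d_W(a,y)+d_W(y,b)-d_W(a,b)\big),\\
H_\theta(a,b)=\{y\in G:\langle a,b\rangle_y^W\le\theta\text{ for all }W\}.
\end{gather*}
There are constants $\theta_0\ge E\ge1$ for which the following hold.
\begin{enumerate}[(M1)]
\item Each $\CC(W)$ is $E$-hyperbolic, and $d_W(a,b)\le E(1+|a^{-1}b|)$. A multicurve cutting $W$ has a projection of diameter at most $E$. If $W$ is an annulus, the orbits of the Dehn twist about its core are $E$-dense in $\CC(W)$. See \cite{MM1} and \cite[Section~2]{MM2}.
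\item If $\partial W$ cuts $V$ and $d_W(a,b)>E$, then
\[
d_V(a,\partial W)+d_V(\partial W,b)\le d_V(a,b)+E .
\]
When $W$ is nested in $V$, this follows from the bounded geodesic image theorem \cite[Theorem~3.1]{MM2}. Otherwise Behrstock's inequality \cite{Behrstock} bounds one of the two terms on the left.
\item For each $\theta$, only finitely many $a\in G$ satisfy $d_W(1,a)\le\theta$ for all $W$. Only finitely many curves $\alpha$ satisfy $d_W(1,\alpha)\le\theta$ for all $W$ cut by $\alpha$, and every curve satisfies this for some $\theta$. These are consequences of the distance formulas in \cite[Theorem~6.12]{MM2} and \cite[Proposition~3.1]{BM08}.
\item For all $a,b,c\in G$, the set $H_{\theta_0}(a,b)\cap H_{\theta_0}(b,c)\cap H_{\theta_0}(a,c)$ is non-empty. We call its elements \emph{medians} of $(a,b,c)$. For each $\theta$, we have $|H_\theta(a,b)|=O\big((1+|a^{-1}b|)^\xi\big)$. Both statements are due to Behrstock and Minsky \cite[Sections 3 and~4]{BM11}.
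\item For each $W$, the number $d_W(a,b)$ can be computed, up to an additive error of at most $E$, in time polynomial in the lengths of given words for $a$ and $b$.
\end{enumerate}

Statement (M5) combines known algorithms, as follows. There are finitely many $G$-orbits of domains, so we may fix $W$ and a pants decomposition containing $\partial W$. Mapping classes act on Dehn--Thurston coordinates by piecewise linear maps \cite{PH}. We can therefore compute the coordinates of the curves of $a\mk$ and $b\mk$, and select from each marking a curve that cuts $W$.

If $W$ is an annulus, the projection of such a curve is given, up to a bounded error, by the ratio of its twisting and intersection coordinates. Otherwise the coordinates describe the intersection of the curve with $W$. The algorithm of Agol, Hass and Thurston \cite{AHT} extracts one component of this intersection, and surgery along $\partial W$ turns it into a vertex of $\CC(W)$. Distances in the curve graph of a fixed punctured surface can be computed in polynomial time by the algorithm of Bell and Webb \cite{BW}, or by continued fractions for the Farey graph.

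If $W=\Sigma$ is closed, translate so that $a=1$ and replace $\mk$ by a curve of the pants decomposition. The two curves are then in minimal position, and we puncture a complementary region. This does not change their distance, as one sees by taking geodesic representatives of all curves and a puncture lying on none of them.

\subsubsection*{Projecting one step}

We say that a pair $(y,y')$ is \emph{$\theta$-parallel} to a pair $(z,z')$ if every domain $W$ satisfies at least one of the following:
\begin{enumerate}[(i)]
\item $d_W(y,z)\le\theta$ and $d_W(y',z')\le\theta$;
\item $d_W(y,y')\le\theta$ and $d_W(z,z')\le\theta$.
\end{enumerate}
There is no bound here on the word distance between $y$ and $z$.

\begin{lemma}\label{L:parallel}
For each $\theta$ there is an $N_\theta$ such that, for any $z,z'\in G$, the element $y^{-1}y'$ takes at most $N_\theta$ values as $(y,y')$ ranges over the pairs $\theta$-parallel to $(z,z')$.
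\end{lemma}

\begin{proof}
We may assume that $z=1$. In this proof, all bounds and finite sets depend only on $\theta$. Put $M=2\theta+2E$, and let $\WW$ be the set of domains $W$ with $d_W(z,z')>M$. Let $(y,y')$ be $\theta$-parallel to $(z,z')$. The members of $\WW$ satisfy (i), so they have $d_W(y,y')>2E$. All other domains have $d_W(y,y')\le M+2\theta$.

\emph{Step 1: If a domain $V$ equals, or is not disjoint from, some $W\in\WW$, then $d_V(y,z)\le M$.}
Suppose that $d_V(y,z)>M$. Then $V$ does not satisfy (i), so $V\ne W$. It satisfies (ii), so $d_V(y',z')>2E$. If $\partial W$ cuts $V$, apply (M2) to the pairs $(z,z')$ and $(y,y')$. This bounds $d_V(z,\partial W)$ and $d_V(y,\partial W)$ by $\theta+E$, whence $d_V(y,z)\le M$. Otherwise $\partial V$ cuts $W$, and we apply (M2) to $(y,z)$ and $(y',z')$. This bounds $d_W(z,\partial V)$ and $d_W(z',\partial V)$ by $\theta+E$, whence $d_W(z,z')\le M$. Both conclusions are contradictions.

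Let $F$ be the subsurface filled by the members of $\WW$. It may be empty or disconnected, and it may have annular components. Boundary curves of $F$ count as curves in $F$. If a curve in $F$ cuts a domain $V$, then $V$ equals, or is not disjoint from, some member of $\WW$.

\emph{Step 2: $F$ belongs to a finite set.}
Let $\alpha$ be a boundary curve of $F$, and let $V$ be cut by $\alpha$. The curve $\alpha$ cuts no member of $\WW$, so $V$ is neither equal to nor nested in such a member. Hence $d_V(z,z')\le M$, and $\partial W$ cuts $V$ for some $W\in\WW$. By (M2), $d_V(z,\partial W)\le M+E$. As $\alpha$ does not cross $\partial W$, we get $d_V(1,\alpha)\le M+2E$. By (M3), there are finitely many possibilities for $\partial F$, and hence for $F$.

\emph{Step 3: $y$ lies in one of a bounded number of cosets $G_Fy_0$, where $G_F\le G$ is the subgroup fixing every curve in $F$.}
For each possible $F$, choose a finite set $\Phi$ of curves in $F$ that fills $F$ and contains its boundary curves. The subgroup fixing each curve of $\Phi$ acts on the curves in $F$ through a finite group, by the Alexander method \cite[Chapter~2]{FM}. So it contains $G_F$ with finite index. If $\varphi\in\Phi$ cuts $V$, Step~1 gives $d_V(y,\varphi)\le M+d_V(1,\varphi)$, which is bounded. By (M3), the curves $y^{-1}\varphi$ lie in a finite set. This proves the claim.

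\emph{Step 4: Conclusion.}
Let $(y_1,y_1')$ and $(y_2,y_2')$ be $\theta$-parallel to $(z,z')$, with $y_2=hy_1$ and $h\in G_F$. Then $h$ fixes each member of $\WW$. We show that $d_W(hy_1',y_2')$ is bounded for every $W$.

If $W\notin\WW$, then $h^{-1}W\notin\WW$, and
\[
d_W(hy_1',y_2')\le d_W(hy_1',hy_1)+d_W(y_2,y_2')\le2(M+2\theta).
\]
If $W\in\WW$, then $d_W(y_1',y_2')\le2\theta$ by (i), so it suffices to show that $h$ moves every point of $\CC(W)$ a bounded distance. If $W$ is not an annulus, $h$ acts trivially on $\CC(W)$. If $W$ is an annulus, $h$ commutes with the Dehn twist about its core, and $d_W(y_1,hy_1)\le2\theta$ by (i). By (M1), $h$ then moves every point by at most $2\theta+2E$.

By (M3), the element $(hy_1')^{-1}y_2'=(y_1^{-1}y_1')^{-1}(y_2^{-1}y_2')$ lies in a finite set. Together with Step~3, this proves the lemma.
\end{proof}

\begin{definition}
For $u\in G$, let $\PP(u)$ be the set of all elements $y^{-1}y'$ such that, for some $p,q\in G$, the element $y$ is a median of $(p,q,1)$ and $y'$ is a median of $(p,q,u)$.
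\end{definition}

By equivariance, if $y$ and $y'$ are medians of $(p,q,a)$ and $(p,q,au)$, then $y^{-1}y'\in\PP(u)$.

\begin{proposition}\label{P:pieces}
There is a constant $C_3$ such that $|\PP(u)|\le C_3(1+|u|)^{2\xi}$ for all $u\in G$.
\end{proposition}

\begin{proof}
Let $p,q,y,y'$ be as in the definition. Choose medians $z$ of $(1,u,y)$ and $z'$ of $(1,u,y')$. We claim that $(y,y')$ is $\theta$-parallel to $(z,z')$ for a constant $\theta$.

Consider first the same configuration in a tree. There $y$ and $y'$ are the projections of $1$ and $u$ to the segment $[p,q]$, and $z$ and $z'$ are the projections of $y$ and $y'$ to $[1,u]$. If the two segments meet, then $y=z$ and $y'=z'$. If they do not, then $y=y'$ and $z=z'$. In each $\CC(W)$, the projections of our eight elements can be approximated by points of a tree, with an additive error depending only on $E$. Medians are then within a bounded distance of the corresponding medians in the tree. This proves the claim.

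Both $z$ and $z'$ lie in $H_{\theta_0}(1,u)$. By (M4), there are $O\big((1+|u|)^{2\xi}\big)$ choices for the pair $(z,z')$. Now apply Lemma~\ref{L:parallel}.
\end{proof}

\subsubsection*{Listing the medians}

\begin{proposition}\label{P:hull}
There is a polynomial-time algorithm that, given a word for $x\in G$, lists a set $H(x)\subset G$ containing every median of $(1,x,a)$, for every $a\in G$.
\end{proposition}

\begin{proof}
Let $\PP$ be the finite set $\bigcup_{a\in\A}\PP(a)$. Put $\theta_1=\theta_0+4E$ and $\theta_2=\theta_1+E(1+\max_{v\in\PP}|v|)$. Let $\DD$ be the set of domains $W$ such that $d_V(1,\partial W)\le\theta_2+E$ for all $V$ cut by $\partial W$. It is finite by (M3).

The algorithm starts by keeping $1$. Whenever it keeps an element, it examines the products $y$ of that element with the members of $\PP$. It uses (M5) to estimate $\langle1,x\rangle_y^W$, with error at most $2E$, for each $W\in y\DD$. This requires only the fixed domains in $\DD$, after translating by $y^{-1}$. It keeps $y$ if all the estimates are at most $\theta_0+2E$. Let $H(x)$ be the set of elements kept.

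Let $y$ be a median of $(1,x,a)$, and take a non-empty word $w$ for $a$. Choose medians of the triples $(1,x,w(t))$, beginning with $1$ and ending with $y$. Consecutive ones differ by members of $\PP$. All of them lie in $H_{\theta_0}(1,x)$, so they pass the test. Hence $y\in H(x)$.

We now show by induction that every element kept lies in $H_{\theta_1}(1,x)$. By (M4) and (M5), this implies that the algorithm runs in polynomial time. By the induction hypothesis and (M1), an examined element $y$ lies in $H_{\theta_2}(1,x)$. Let $W$ be a domain with $\langle1,x\rangle_y^W>E$. Then $d_W(y,1)>E$ and $d_W(y,x)>E$. For $V$ cut by $\partial W$, add the inequalities (M2) for the pairs $(y,1)$ and $(y,x)$, and use $d_V(1,x)\le d_V(1,\partial W)+d_V(\partial W,x)$. The result is
\[
d_V(y,\partial W)\le\langle1,x\rangle_y^V+E\le\theta_2+E .
\]
So $W\in y\DD$, and $W$ is among the domains tested. If $y$ is kept, it follows that $y\in H_{\theta_1}(1,x)$.
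\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:test}]
Let $\ell=\max_{u\in U}|u|$, and choose $J\ge1$ such that $C_3(1+J\ell)^{2\xi}\le2^{\varepsilon J}$. Divide each sequence $(u_1,\dots,u_r)\in U^r$ into $l=\lceil r/J\rceil$ consecutive blocks of $J$ terms, the last block possibly being shorter. Let $g_1,\dots,g_l$ be the products of the blocks.

Define $P(r,t)$ to be the set of all products $v_1\cdots v_l$ with $v_i\in\PP(g_i)$, over all sequences of total cost at most $t$. By Proposition~\ref{P:pieces},
\[
|P(r,t)|\le2^t\,2^{\varepsilon Jl}\le2^{\varepsilon J}\,2^{\,t+\varepsilon r}.
\]

There are finitely many possible blocks. Their costs and their sets $\PP(g_i)$ form a finite table, which is built into the algorithm. Given $x$, the algorithm computes $H(x)$ and forms a directed graph on $H(x)\times\{0,\dots,l\}$. For each possible $i$-th block, with product $g$, and all $y,y'\in H(x)$ with $y^{-1}y'\in\PP(g)$, there is an edge from $(y,i-1)$ to $(y',i)$. Its weight is the cost of the block. The algorithm accepts if some path from $(1,0)$ to $(x,l)$ has weight at most $t$. This takes polynomial time, and acceptance implies $x\in P(r,t)$.

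Conversely, suppose that $x=u_1\cdots u_r$ with total cost at most $t$. Choose medians $y_i$ of $(1,x,g_1\cdots g_i)$, with $y_0=1$ and $y_l=x$. They lie in $H(x)$, and $y_{i-1}^{-1}y_i\in\PP(g_i)$. So the algorithm accepts.
\end{proof}

\section{Computing lex-representatives}\label{S:lex}

We can now prove statement (B), which completes the proof of Theorem~\ref{T:main}.

\begin{theorem}\label{T:extend}
There is a deterministic algorithm that, given $\omega(g)$, computes $\omega(ga)$ for all $a\in\A$, and whose running time satisfies $\sum_{|g|=m}\tau(g)\le\poly(m)\lambda^m$.
\end{theorem}

\begin{proof}
\emph{Choice of constants.}
Choose an even integer $\beta$ with $4C_12^{-\beta/2}\le\frac12$. Then choose $A$ with $2\cdot2^{-A/(2C_0)}\le2^{-\beta}$. Finally choose $D$ so large that Lemma~\ref{L:progress} holds and $\lambda^K\ge2^\beta$, where $K=AD$. Let $R$ and $r_0$ be given by Proposition~\ref{P:apart}.

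Let $U=L_K$, regarded as a subset of $G$. Put $c_0=\lceil\log_2(C_1\lambda^K)\rceil+1$. Give the fast words of $U$ cost $c_0$, and the slow words cost $c_0-\beta$. By Proposition~\ref{P:growth}, there are at most $2^{c_0-1}$ fast words and at most $2^{c_0-\beta-1}$ slow ones, so this is a cost function.

A sequence of $r$ words of $U$, at least half of them slow, has total cost at most $T_r=r(c_0-\beta/2)$. Since $2^{c_0}\le4C_1\lambda^K$, we have
\begin{equation}\label{E:gain}
2^{T_r+r}\le\lambda^{rK}.
\end{equation}
We use the test of Theorem~\ref{T:test} for these costs, with $\varepsilon=1$.

\emph{The algorithm.}
Let $w=\omega(g)$ have length $m\ge1$; the case $m=0$ is trivial. We run one search for each quadruple $(i,j,f,f')$ of the following kind. The integers $i<j$ are multiples of $K$ in $[0,m-1]$ with $r=(j-i)/K\ge r_0$, and $f,f'\in G$ have length at most $R$.

Put $y=w(i)f$ and $y'=w(j)f'$. The search builds sets $V_0=\{y\},V_1,\dots,V_r$. For $l\ge1$, the set $V_l$ consists of those $x\in V_{l-1}U$ for which there is an integer $t\in[0,T_r]$ such that the test accepts both
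\[
(y^{-1}x,\;l,\;t)\qquad\text{and}\qquad(x^{-1}y',\;r-l,\;T_r-t).
\]
Let $V$ be the set of elements within word distance $R+(r_0+1)K+1$ of a vertex of $w$ or of an element found by some search. For each $a\in\A$, the algorithm returns the lexicographically least label of a shortest path from $1$ to $ga$ in the subgraph spanned by $V$. This is found by breadth-first search.

\emph{Correctness.}
It suffices to show that $V$ contains all vertices of $q=\omega(ga)$. We have $m-1\le|q|\le m+1$. Among the multiples of $K$ in $[0,m-1]$, the first is $R$-close for $w$ and $q$. So is the last, because $R\ge2K+2$. The vertices of $q$ after this last time lie in $V$.

Let $i$ and $j=i+rK$ be consecutive $R$-close times in this range. If $r<r_0$, the vertices of $q$ between them lie in $V$. If $r\ge r_0$, the windows of $q[i,j]$ belong to $U$, and by Proposition~\ref{P:apart} their total cost is at most $T_r$. Consider the search with $y=q(i)$ and $y'=q(j)$. By induction on $l$, it finds $q(i+lK)\in V_l$: take for $t$ the cost of the first $l$ windows. Hence these vertices of $q$ also lie in $V$.

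\emph{Running time.}
There are $O(m^2)$ searches, and all elements involved are given by words of length $O(m)$. So $\tau(g)$ is at most $\poly(m)$ times one plus the total size of the sets $V_l$ with $l\ge1$, over all searches.

Fix $(i,j,f,f')$ and $l\ge1$. We count the pairs $(w,x)$ with $w\in L_m$ and $x\in V_l$. For such a pair, put $x_1=y^{-1}x$ and $x_2=x^{-1}y'$. Then
\[
(x_1,x_2)\in P(l,t)\times P(r-l,T_r-t)
\]
for some $t\in[0,T_r]$. By Theorem~\ref{T:test} and \eqref{E:gain}, there are at most $(T_r+1)C_2^2\lambda^{rK}$ possibilities for $(x_1,x_2)$.

The factor $w[i,j]$ is the lex-representative of $fx_1x_2f'^{-1}$, so it is determined by $(x_1,x_2)$. The rest of $w$ can be chosen in at most $s_is_{m-j}\le C_1^2\lambda^{m-rK}$ ways, and then $x=w(i)fx_1$ is determined. So there are at most $(T_r+1)C_1^2C_2^2\lambda^m$ pairs $(w,x)$. Summing over $l$ and over the searches proves the theorem.
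\end{proof}

\section{Counting and worst-case complexity}\label{S:complexity}

In \cite{GGM}, counting comes first and generation is deduced from it. Here the order is reversed, following the principle of Jerrum, Valiant and Vazirani \cite{JVV}.

\begin{corollary}
Fix $\Gamma$ and a generating set as in Theorem~\ref{T:main}. There is a randomised algorithm that, given $k\ge1$ and $0<\varepsilon<1$, runs in time polynomial in $k$ and $1/\varepsilon$, and with probability at least $3/4$ returns the number of elements of length $k$ up to a factor $1\pm\varepsilon$.
\end{corollary}

\begin{proof}
Applying \eqref{E:pk} repeatedly expresses $b_k$ as $b_1^k$ times a product of $k-1$ of the probabilities $p_j$. For $\Gamma=G$, the required number is $b_k$ times the probability that $\textsc{Ball}(k)$ returns a word of length $k$. For $\Gamma=B_n$, it is $b_k(2e_0k+1)$ times the probability that a trial in Theorem~\ref{T:braid} succeeds.

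Each of these $k$ probabilities is at least $1/\poly(k)$, and belongs to an experiment that runs in expected polynomial time. By Chebyshev's inequality, polynomially many repetitions estimate it up to a factor $1\pm\varepsilon/(4k)$, with failure probability at most $1/(8k)$. Multiply the estimates. Finally, stop the computation if it exceeds eight times the polynomial bound on its expected time. This adds at most $1/8$ to the failure probability.
\end{proof}

Our algorithm may take exponential time with a small probability. For some generating sets, it is unlikely that long runs can be avoided.

\begin{proposition}\label{P:worst}
For each $n\ge6$, there is a finite symmetric generating set of $B_n$ for which computing the length is NP-hard. For this set, unless $\mathrm{NP}=\mathrm{coNP}$, no randomised algorithm with worst-case time $\poly(k)$ can output exactly the braids of length $k$, each with positive probability. This holds even if the algorithm is allowed to give up on some runs.
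\end{proposition}

\begin{proof}
Myasnikov, Nikolaev and Ushakov \cite{MNU} give a finite subset $Q$ of $F_2\times F_2$ for which the following problem is NP-complete: given $g$, and $m$ in unary, decide whether $g$ is a product of at most $m$ elements of $Q$. We may assume that $1\in Q$. The commutator subgroup of $B_3$ is free of rank two. So $F_2\times F_2$ embeds in $B_3\times B_3\le B_n$ as a group of braids of exponent sum zero.

Take as generators the $\sigma_i$, the braids $h\Delta^2$ with $h\in Q$, and their inverses. The braids $h\Delta^2$ are the only generators with the largest exponent sum $n(n-1)$. Hence $g\Delta^{2m}$ has length at most $m$ if and only if $g$ is a product of $m$ elements of $Q$. This proves the first assertion.

Suppose that an algorithm as in the statement exists. A run on input $k$ that outputs a word for a given braid is then a certificate, checkable in polynomial time, that this braid has length $k$. The length of $g\Delta^{2m}$ is linearly bounded in the size of the instance. So the assertion that it exceeds $m$ has such a certificate, and the complement of an NP-complete problem lies in NP.
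\end{proof}

For the Artin generators, we do not know whether Theorem~\ref{T:main} holds with an expected running time that is polynomial in $n$ as well as in $k$.

\end{document}
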